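\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\fa{{\mathfrak a}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\Spec{{\rm Spec}\,}
\def\gr{{\rm gr}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\let\epsilon\varepsilon
\let\phi=\varphi

\begin{document}

\title[Algebraization along valuations]{Algebraization of local rings along valuations and resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we reduce Grothendieck's conjecture on resolution of singularities of quasi-excellent schemes to schemes of finite type, in all dimensions and in every characteristic, including mixed characteristic. It is enough to construct normal crossings models of smooth varieties over $k(t)$ and over absolutely unramified complete discretely valued fields, without changing a model where it already has normal crossings. A reduction to finite type was known in characteristic zero. We prove the analogous reduction for local uniformization, and show unconditionally that along a rank one valuation every quasi-excellent local domain becomes formally algebraic after a blowup.
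\end{abstract}

\maketitle

\section{Introduction}

Suppose that $R$ is a Noetherian local domain with maximal ideal $m_R$, and that $\nu$ is a valuation of its quotient field which dominates $R$. Write $V_\nu$ for the valuation ring and
$$
\gr_\nu(R)=\bigoplus_\gamma\ \{f\in R\mid \nu(f)\ge\gamma\}/\{f\in R\mid \nu(f)>\gamma\}
$$
for the associated graded ring. A {\it birational extension of $R$ along $\nu$} is the localization, at the center of $\nu$, of a finitely generated $R$-subalgebra of $V_\nu$.

Ramification along a valuation is studied in \cite{C1}, \cite{CP}, \cite{CV} and \cite{C2} by blowing up until the rings are regular and the relevant elements are monomials. The monomialization theorems behind this method are proven for local rings of algebraic varieties. The natural setting for such blowing up is much larger. Grothendieck showed that quasi-excellence is necessary for a theory of resolution of singularities, and conjectured that it is sufficient (Section IV.7.9 \cite{EGA}). This is known in characteristic zero (\cite{H}, \cite{Te}), in dimension two \cite{L}, and in dimension three \cite{CoP2}. The theorem of \cite{CoP2} came ten years after the theorem for three dimensional varieties \cite{CoP1}, and has a new proof. We show that in every dimension, the problem for quasi-excellent schemes is no harder than the problem for schemes of finite type.

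All schemes in this paper are Noetherian. Suppose that $Z$ is a closed subset of a quasi-excellent scheme $X$. A point $x$ is {\it good} for $(X,Z)$ if $\cO_{X,x}$ is regular and $Z$ is defined at $x$ by the product of part of a regular system of parameters. The remaining points form a closed set $\Sigma(X,Z)$. It is empty precisely when $X$ is regular and $Z$ is a simple normal crossings (SNC) divisor. A blowup has {\it center in} a closed set $\Sigma$ if the ideal which is blown up is trivial outside of $\Sigma$. A {\it resolution of $(X,Z)$} is a blowup $f:X'\to X$ with center in $\Sigma(X,Z)$ such that $\Sigma(X',f^{-1}(Z))=\emptyset$.

Blowing up does not increase the dimension. We also use the following standard facts.
\begin{enumerate}
\item[1)] A composite of blowups whose centers lie over a closed set $\Sigma$ is a blowup with center in $\Sigma$ (Lemme 5.1.4 \cite{RG}).
\item[2)] A blowup of an open subscheme or of a localization of $X$ extends to $X$, by taking the schematic closure of its center.
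\item[3)] If $X$ is integral and a nonzero ideal sheaf $\fp$ is invertible outside of $\Sigma$, then the blowup of $\fp\fp^{-1}$ has center in $\Sigma$ and makes $\fp$ invertible.
\end{enumerate}

Suppose that $C$ and $C_0$ are Noetherian rings, with nonzero divisors $\pi\in C$ and $t\in C_0$. We will say that $(C,\pi)$ and $(C_0,t)$ are {\it formally equal} if the $\pi$-adic completion of $C$ and the $t$-adic completion of $C_0$ are identified with the same ring $B$, and $\sqrt{\pi B}=\sqrt{tB}$. Schemes $U$ and $U_0$ of finite type over $C$ and $C_0$ are then formally equal if $U\otimes_CB\cong U_0\otimes_{C_0}B$ over $B$. In this case the closed sets $V(\pi)\subset U$ and $V(t)\subset U_0$ are identified.

\begin{Lemma}\label{LemmaF}
Suppose that $U$ and $U_0$ are formally equal. Then ideal sheaves on $U$ containing a power of $\pi$ correspond to ideal sheaves on $U_0$ containing a power of $t$, and the blowups of corresponding ideals are formally equal. A point of $V(\pi)$ is good for $(U,V(\pi))$ if and only if it is good for $(U_0,V(t))$.
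\end{Lemma}

\begin{proof}
Both kinds of ideals correspond to the ideals on $U\otimes_CB$ which contain a power of $\pi$, and blowing up commutes with the flat base changes to $B$. Let $\cO$ be the local ring of $U$ at a point of $V(\pi)$, and let $\fq_1,\ldots,\fq_r$ be the minimal primes of $\pi\cO$. The point is good if and only if $\cO$ is regular, each $\cO/\fq_i$ has dimension $\dim\cO-1$, and $\cO/(\fq_1+\cdots+\fq_r)$ is regular of dimension $\dim\cO-r$. These conditions only depend on $\hat\cO$ and $\cO/\sqrt{\pi\cO}$, which are the same for $U$ and $U_0$.
\end{proof}

A {\it base ring} is a discrete valuation ring $\Lambda$ with uniformizer $t$ of one of the following two types. Either $\Lambda=k[t]_{(t)}$ for a field $k$, or $\Lambda$ is complete of characteristic zero and $t=p$ is a prime number. A local ring is {\it algebraic} if it is essentially of finite type over a base ring. Consider the following statement.

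\vskip .1truein
\noindent ${\bf M}(d)$: {\it If $X$ is a flat quasi-projective scheme of dimension $\le d$ over a base ring, and the generic fiber of $X$ is smooth, then $(X,V(t))$ has a resolution.}
\vskip .1truein

\noindent In residue characteristic zero ${\bf M}(d)$ is true, by Hironaka's theorem in the form given in \cite{Sz}. Our main theorem is the following.

\begin{Theorem}\label{TheoremG}
Suppose that ${\bf M}(d)$ holds. Let $X$ be an integral quasi-excellent scheme of dimension $\le d$, and let $Z$ be a proper closed subset which contains the singular locus of $X$. Then there is a blowup $f:X'\to X$ such that $X'$ is regular and $f^{-1}(Z)$ is an SNC divisor.

If $X$ is a scheme over a field, then $f$ has center in $\Sigma(X,Z)$. In general, $f$ has center in $\Sigma(X,Z)\cup V(n)$ for some positive integer $n$. If $X$ has characteristic $p>0$, then ${\bf M}(d)$ is only needed for the base rings $k[t]_{(t)}$ of characteristic $p$.
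\end{Theorem}

In particular, if all pairs $(X,Z)$ as above with $X$ an algebraic variety of characteristic $p$ have resolutions, then so do all such pairs with $X$ quasi-excellent of characteristic $p$. The theorem has content for varieties as well, since ${\bf M}(d)$ only concerns degenerations of smooth varieties.

There is a parallel theorem along a valuation, which makes no global hypothesis. We will say that $\nu$ has {\it embedded local uniformization} over $R$ if for every nonzero $f\in R$ there are $a_1,\ldots,a_s,b\in R$, with $b\ne0$ and $a_i/b\in V_\nu$, such that the birational extension $R_1$ along $\nu$ determined by $R[a_1/b,\ldots,a_s/b]$ is regular and $bf$ is a monomial in $R_1$. Here a {\it monomial} is a unit times a product of powers of the members of a regular system of parameters.

\begin{Theorem}\label{TheoremL}
Suppose that embedded local uniformization holds for rank one valuations over algebraic local domains of dimension $\le d$. Then it holds for rank one valuations over all quasi-excellent local domains $R$ of dimension $\le d$. Further, if $\nu$ is a valuation of any rank dominating such a ring $R$, and $0\ne f\in R$, then $f$ is a monomial in some regular birational extension of $R$ along $\nu$.

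If $R$ has characteristic $p>0$, then the hypothesis is only needed for local rings of algebraic varieties of characteristic $p$.
\end{Theorem}

Both theorems rest on the following algebraization theorem, which is unconditional.

\begin{Theorem}\label{TheoremA}
Suppose that $R$ is a quasi-excellent local domain and $C\supset R$ is a domain of finite type over $R$. Suppose that $m_RC=\pi C$ for a nonzero nonunit $\pi$, and that $C[1/\pi]$ is regular. If $R$ does not contain a field, suppose also that $\pi\in\sqrt{pC}$, where $p$ is the characteristic of $R/m_R$.

Then there is a base ring $\Lambda$ and a flat $\Lambda$-algebra $C_0$ of finite type, with smooth generic fiber and $\dim C_0\le\dim C$, such that $(C,\pi)$ and $(C_0,t)$ are formally equal. The residue field of $\Lambda$ is $R/m_R$, and $\Lambda$ contains a field if and only if $R$ does.
\end{Theorem}

\begin{Corollary}\label{CorollaryV}
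Suppose that $\nu$ is a rank one valuation dominating a quasi-excellent local domain $R$. Then there is a birational extension $R_1$ of $R$ along $\nu$ and an algebraic local ring $A$ such that $\hat R_1\cong\hat A$. Further, $\gr_\nu(R_1)\cong\gr_{\nu_0}(A/H)$ for some prime ideal $H$ of $A$ and some rank one valuation $\nu_0$ dominating $A/H$.
\end{Corollary}

The closest earlier result is the theorem of Temkin \cite{Te}, who deduced resolution of quasi-excellent schemes of characteristic zero from resolution of varieties. He localizes the problem to a neighborhood of the closed fiber of a blowup of a local ring, and algebraizes this neighborhood by a theorem of Elkik \cite{E}. We use both of these steps. There are two obstacles outside of characteristic zero, and we know of no earlier reduction of this kind there.

The first is that Elkik's theorem requires a smooth generic fiber, while in characteristic $p$ the generic fiber is only regular. We show in Section \ref{SecField} that it becomes smooth when the uniformizer and the coefficient field are moved into general position. The idea of moving the coefficient field is due to Gabber, who used it to obtain smoothness at the generic points (Expos\'e IV \cite{ILO}). We need smoothness at every point.

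The second obstacle occurs in mixed characteristic, where $V(p)$ is larger than the closed fiber, so that the neighborhood is not topologically of finite type over a discrete valuation ring. In Section \ref{SecComp} we use induction on the dimension to remove all bad points from the components of $V(p)$ which leave the closed fiber. The remaining bad points then have $p$-adic neighborhoods. The blowups used for this, and in Section \ref{SecVal}, are dilatations in the sense of N\'eron. Similar blowups are used by Novacoski and Spivakovsky \cite{NS} to reduce local uniformization to rank one. Reductions in the other direction, to complete local rings, are studied in \cite{HOST} and, in dimension three, in Proposition 4.8 \cite{CoP2}.

Theorem \ref{TheoremA} is proven in Section \ref{SecField}, Corollary \ref{CorollaryV} and Theorem \ref{TheoremL} in Section \ref{SecVal}, and Theorem \ref{TheoremG} in Section \ref{SecRes}.

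We emphasize that Theorems \ref{TheoremG} and \ref{TheoremL} are reductions. We do not prove their hypotheses, which are open in positive residue characteristic when $d\ge4$. Also, in mixed characteristic our blowup may modify regular points of finitely many fibers $V(p)$. We do not know if this can be avoided.

\section{A modification of the coefficient field}\label{SecField}

Suppose that $\Lambda$ is a discrete valuation ring with uniformizer $t$, and let $P$ be the $t$-adic completion of $\Lambda[T_1,\ldots,T_n]$. Then $P[1/t]$ is a Tate algebra. It is regular, its maximal ideals have height $n$, and their residue fields are finite over $\hat\Lambda[1/t]$. In a quotient domain of $P[1/t]$ all maximal ideals have the same height (see \cite{BGR}).

We will say that $B=P/I$ is {\it smooth away from $t$} if at every maximal ideal $\fn$ of $P[1/t]$ containing $I$, the ideal $I$ is generated by elements $f_1,\ldots,f_c$ such that the matrix $(\partial f_i/\partial T_j)$ has rank $c$ modulo $\fn$. If $\Lambda$ has characteristic zero, this holds whenever $B[1/t]$ is regular. We use the following theorem (Th\'eor\`eme 7 \cite{E}; see also \cite{Te}).

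\begin{Theorem}[Elkik]\label{TheoremE}
Suppose that $\Lambda$ is Henselian and $B$ is smooth away from $t$. Then $B$ is the $t$-adic completion of a $\Lambda$-algebra of finite type whose generic fiber is smooth.
\end{Theorem}

The next lemma is a form of the general position argument of Serre and of Eisenbud and Evans \cite{EE}. We include the proof, since we need to restrict the coefficients.

\begin{Lemma}\label{LemmaP}
Suppose that $A$ is a Noetherian ring of finite dimension, and that $\cC$ is an infinite subset of a subfield of $A$ which is closed under addition and multiplication. Let $Q$ be a projective $A$-module, generated by $s_1,\ldots,s_m$, whose rank at each prime $\fp$ is larger than $\dim A/\fp$. Then there are $c_2,\ldots,c_m\in\cC$ such that $s_1+\sum c_is_i$ is nonzero in every fiber $Q\otimes\kappa(\fp)$.
\end{Lemma}

\begin{proof}
Let $\delta(\fp)=\dim A/\fp+1$, and let $\rho(\fp)$ be the dimension of the span of $s_1,\ldots,s_m$ in $Q\otimes\kappa(\fp)$. We have
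\begin{equation}\label{eqP}
\rho(\fp)\ge\min(m,\delta(\fp))\quad\mbox{for all }\fp.
\end{equation}
It suffices to show that if any $m\ge2$ elements satisfy (\ref{eqP}), then so do the $m-1$ elements $s_i'=s_i+c_is_m$, $i<m$, for suitable $c_i\in\cC$. We can then descend to $m=1$.

Call $\fp$ critical if $\rho(\fp)=\delta(\fp)<m$. Suppose that $\fp$ is critical, with $\rho(\fp)=j$. If $\fq\subsetneq\fp$ and $\rho(\fq)\le j$, then (\ref{eqP}) gives $\rho(\fq)\ge\delta(\fq)>j$, which is impossible. Thus $\fp$ is a generic point of the closed set $\{\rho\le j\}$, and there are only finitely many critical primes.

Passing to the $s_i'$ lowers $\rho$ by at most one. So the required inequality holds at every prime which is not critical, for any choice of the $c_i$. At a critical prime choose a nontrivial relation $\sum\lambda_is_i=0$ in the fiber. Then
$$
\sum_{i<m}\lambda_is_i'=\Bigl(\sum_{i<m}\lambda_ic_i-\lambda_m\Bigr)s_m,
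$$
so $\rho$ does not drop if $\sum_{i<m}\lambda_ic_i\ne\lambda_m$. The infinite set $\cC$ injects into every residue field, so these finitely many conditions can be satisfied together.
\end{proof}

\begin{Proposition}\label{PropS}
Suppose that $k$ is a field of characteristic $p>0$, $P=k[T_1,\ldots,T_n][[\pi]]$, and $B=P/I$ is such that $B[1/\pi]$ is regular. Then there is a subfield $k'\cong k$ of $P$ and a generator $\pi'$ of $\pi P$ such that
$$
P=k'[T_1,\ldots,T_n][[\pi']],
$$
and $B$ is smooth away from $\pi'$ with respect to this presentation.
\end{Proposition}

\begin{proof}
Fix a $p$-basis $\{a_\lambda\}$ of $k$. For a finite set $F$ of indices, let
$$
k_F=k^p(a_\lambda\mid\lambda\notin F),\qquad P_F=k_F[T_1^p,\ldots,T_n^p][[\pi^p]].
$$
The elements $a_\lambda$ for $\lambda\in F$, together with $T_1,\ldots,T_n$ and $\pi$, are a $p$-basis of $P$ over $P_F$. Denote them by $h_1,\ldots,h_N$, where $N=n+|F|+1$. The module $\Omega_F=\Omega_{P/P_F}$ is free on $dh_1,\ldots,dh_N$.

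We first choose $F$. Let $L=k((\pi))$ and $L_F=k_F((\pi^p))$. The $L_F$ form a downward directed family of subfields of finite index in $L$, whose intersection is $L^p$. By a standard lemma (Section $0_{\rm IV}$.21.8 \cite{EGA}, Section 30 \cite{M}), for every finite extension $\kappa$ of $L$ we therefore have
\begin{equation}\label{eqD}
\dim_\kappa\Omega_{\kappa/L_F}=\dim_L\Omega_{L/L_F}=|F|+1
\end{equation}
when $F$ is sufficiently large.

Let $\fn$ be a maximal ideal of $P[1/\pi]$ containing $I$, with residue field $\kappa$. Consider the exact sequence
$$
\fn/\fn^2\to\Omega_F\otimes\kappa\to\Omega_{\kappa/P_F}\to0.
$$
The first two terms have dimensions $n$ and $N$, and the last is a quotient of $\Omega_{\kappa/L_F}$. By (\ref{eqD}), the first map is injective for large $F$. Since $B[1/\pi]$ is regular, $I$ is generated at $\fn$ by part $f_1,\ldots,f_c$ of a regular system of parameters. Thus $df_1,\ldots,df_c$ are independent in $\Omega_F\otimes\kappa$. This remains true in a neighborhood of $\fn$, and when $F$ is enlarged. By quasi-compactness, one set $F$ works for all $\fn$.

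For this $F$, the $B[1/\pi]$-module
$$
Q=\bigl((\Omega_F\otimes_PB)/dI\bigr)[1/\pi]
$$
is projective. Its rank at $\fn$ is $(n-c)+|F|+1$, and $n-c$ is the dimension of the component of $\Spec B[1/\pi]$ through $\fn$. So its rank at every prime $\fp$ is at least $\dim(B[1/\pi]/\fp)+|F|+1$.

Now let $\cC=\pi^p\FF_p[\pi^p]$. Elements of $\cC$ have zero differential, so for $g\in P$ and $c_j\in\cC$,
$$
d\Bigl(g+\sum c_jh_j\Bigr)=dg+\sum c_j\,dh_j.
$$
Apply Lemma \ref{LemmaP} to the generators $dg,dh_1,\ldots,dh_N$ of $Q$, with $g=\pi$. We obtain $\pi'=\pi+\sum c_jh_j$ such that $d\pi'$ is nonzero in every fiber. Then $Q/(d\pi')$ is projective, of rank one less. Repeat this in the successive quotients, with $g=a_\lambda$ for each $\lambda\in F$. The bound on the rank of $Q$ allows $|F|+1$ steps in all. We obtain
$$
\pi'\equiv\pi,\quad a_\lambda'\equiv a_\lambda\pmod{\pi^pP}\qquad(\lambda\in F)
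$$
such that at every $\fn$ as above,
\begin{equation}\label{eqI}
df_1,\ldots,df_c,\ d\pi',\ da_\lambda'\ (\lambda\in F)\quad\mbox{are independent in }\Omega_F\otimes\kappa.
\end{equation}
The element $\pi'$ generates $\pi P$. The differentials $d\pi'$, $da'_\lambda$ and $dT_j$ are a basis of $\Omega_F$, since they are congruent to the original basis modulo $\pi$.

The field $k$ is formally \'etale over the polynomial ring $\FF_p[a_\lambda]$ on a $p$-basis (Section 26 \cite{M}). Hence $k\to P/\pi P$ lifts to a homomorphism $k\to P$ which takes $a_\lambda$ to $a'_\lambda$ for $\lambda\in F$, and fixes the other $a_\lambda$. Let $k'$ be its image. Comparing $\pi$-adic graded rings, we see that $P=k'[T_1,\ldots,T_n][[\pi']]$.

Let $\partial'_j$ be the partial derivative with respect to $T_j$ in this presentation. It is continuous, and kills all $p$-th powers and all $a_\lambda$ with $\lambda\notin F$. So it kills $P_F$, and defines a linear form on $\Omega_F$. This form vanishes on $d\pi'$ and the $da'_\lambda$, so $\partial'_jf$ is the coefficient of $dT_j$ in $df$ with respect to the new basis. Thus (\ref{eqI}) says that $(\partial'_jf_i)$ has rank $c$ modulo $\fn$.
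\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremA}]
Let $k=R/m_R$, and let $B$ be the $\pi$-adic completion of $C$. The homomorphism $C\to B$ is regular, since $C$ is quasi-excellent (IV.7.4.6 \cite{EGA}). Thus $B[1/\pi]$ is regular. Since $m_RC=\pi C$, the ring $B$ is an $\hat R$-algebra, and $B/\pi B$ is of finite type over $k$.

Suppose that $R$ does not contain a field. Let $\Lambda\to\hat R$ be a Cohen ring. The $p$-adic and $\pi$-adic topologies of $B$ agree, and $B/pB$ is of finite type over $k$. So $B$ is a quotient of the $p$-adic completion of a polynomial ring over $\Lambda$. It is smooth away from $p$, since $\Lambda$ has characteristic zero. Theorem \ref{TheoremE} gives $C_0$.

Suppose that $R$ contains a field. A coefficient field of $\hat R$ presents $B$ as a quotient of $k[T_1,\ldots,T_n][[\pi]]$. In characteristic zero $B$ is smooth away from $\pi$, and in positive characteristic we can arrange this by Proposition \ref{PropS}. Let $\Lambda=k[t]_{(t)}$, where $t$ maps to the chosen uniformizer and $k$ to the chosen coefficient field. Theorem \ref{TheoremE} gives an algebra over the Henselization $\Lambda^h$. This algebra, and the smoothness of its generic fiber, descend to an \'etale $\Lambda$-algebra $\Lambda'$ with $\Lambda'/t\Lambda'=k$. The descended algebra $C_0$ is of finite type over $\Lambda$ and has the same completion $B$.

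In both cases, the $t$-torsion of $C_0$ is killed by a power of $t$, so it injects into $B$ and is zero. Thus $C_0$ is flat. After inverting an element of $1+tC_0$, every irreducible component of $\Spec C_0$ meets $V(t)$. The dimension of such a component is attained at the closed points of its special fiber, so $\dim C_0=\dim B\le\dim C$.
\end{proof}

\section{Uniformization along a valuation from that of an algebraic local ring}\label{SecVal}

Suppose that $\nu$ is a rank one valuation dominating a quasi-excellent local domain $R$, and that $0\ne f\in R$. Choose $\pi\in m_R$ of smallest value. Replacing $f$ with a multiple, we may assume that $\pi$ divides $f$ and that $R[1/f]$ is regular. If $R$ does not contain a field, we also assume that $p$ divides $f$. Since $\nu$ has rank one, there is an $N$ with $N\nu(\pi)\ge\nu(f)$. Define
\begin{equation}\label{eqC}
C=R[\,m_R/\pi,\ \pi^N/f\,]\subset V_\nu.
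\end{equation}
Then $m_RC=\pi C$, $f$ divides $\pi^N$ in $C$, and $C[1/\pi]=R[1/f]$. So Theorem \ref{TheoremA} gives $(C_0,t)$, formally equal to $(C,\pi)$, with $\dim C_0\le\dim R$.

Let $\hat V$ be the $\pi$-adic completion of $V_\nu$. It is a rank one valuation ring with the same value group, and we write $\nu$ for its valuation. Completing $C\to V_\nu$, we obtain homomorphisms
$$
C_0\to B\to\hat V.
$$
Let $A$ be the local ring of $C_0$ at the center of $\hat V$, let $H$ be the kernel of $A\to\hat V$, and let $\nu_0$ be the induced valuation dominating $\overline A=A/H$. We have $0<\nu(t)<\infty$, so $t\notin H$ and $\nu_0$ has rank one.

\begin{proof}[Proof of Corollary \ref{CorollaryV}]
Let $R_1$ be the localization of $C$ at the center of $\nu$. The rings $R_1$ and $A$ have the same completion. They also have the same image in $\hat V/\pi^j\hat V$ for every $j$. So $\gr_\nu(R_1)$ and $\gr_{\nu_0}(\overline A)$ are the same subring of $\gr_\nu(\hat V)$.
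\end{proof}

\begin{Lemma}\label{LemmaV}
Suppose that $\nu_0$ has embedded local uniformization over $\overline A$. Then there is a blowup $U_0$ of $\Spec C_0$, with center in $V(t)$, such that the center of $\hat V$ is a good point of $(U_0,V(t))$.
\end{Lemma}

\begin{proof}
By 1) and 2) of the Introduction, we may blow up successive local rings at the center of $\hat V$. The ring $A_H$ is regular, since $t\notin H$. Let $u_1,\ldots,u_h\in H$ be regular parameters in $A_H$, and choose $g\in A\setminus H$ with $gH\subset(u_1,\ldots,u_h)$. A bar will denote the class in $\overline A$.

Apply embedded local uniformization to $\overline g\overline t$. We obtain $a_i,b\in A$ such that the birational extension $\overline A_1$ determined by the $\overline a_i/\overline b$ is regular, and $\overline M$ is a monomial in $\overline A_1$, where $M=bgt$. Choose $e$ with $e\nu(t)\ge\nu(M)$.

The ideal $(\overline M,\overline t^e)$ is generated by two monomials. It can be made invertible by blowing up intersections of two components of the successive preimages of $V(\overline M)$. Indeed, let $m_i$ be the orders of $\overline t^e/\overline M$ along the components. Among the pairs of components which meet and have $m_i>0>m_j$, blow up one for which $m_i-m_j$ is largest. This lowers either the largest such difference or the number of pairs attaining it.

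Let $\overline A_2$ be the resulting local ring at the center of $\nu_0$. It is regular, $\overline M$ is a monomial in it, and $\overline M$ divides $\overline t^e$. Each of the blowups adjoins a quotient whose denominator divides $\overline M$. So for some $l\ge1$ and $c_1,\ldots,c_r\in A$, the ring $\overline A_2$ is a localization of $\overline A[\overline c_1/\overline M^l,\ldots,\overline c_r/\overline M^l]$.

Blow up the ideal $(c_1,\ldots,c_r,M^l,t^{el})$ of $A$. The local ring $A_2$ at the center of $\hat V$ is a localization of
$$
A[c_1/M^l,\ldots,c_r/M^l,t^{el}/M^l].
$$
If $H_2$ is the kernel of $A_2\to\hat V$, then $A_2/H_2=\overline A_2$. Since $M$ divides a power of $t$ in $A_2$, the ring $A_2[1/t]$ is a localization of $A[1/M]$. There $g$ is a unit, so $H_2A_2[1/t]$ is generated by the $u_i$. Hence for some $c$,
$$
t^cH_2\subset(u_1,\ldots,u_h)A_2.
$$

Now blow up $(u_1,\ldots,u_h,t^{c+1})$. The local ring $A_3$ at the center of $\hat V$ is a localization of $A_2[u_1',\ldots,u_h']$, where $u_i'=u_i/t^{c+1}$ maps to zero in $\hat V$. We have
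\begin{equation}\label{eqH}
H_2A_3\subset t(u_1',\ldots,u_h').
\end{equation}
It follows that $A_3/(u_1',\ldots,u_h')=\overline A_2$. The localization of $A_3$ at the prime $(u_1',\ldots,u_h')$ is $A_H$, so $\dim A_3\ge h+\dim\overline A_2$. Thus $A_3$ is regular, and the $u'_i$, together with lifts of regular parameters in $\overline A_2$, are regular parameters in $A_3$.

Finally, $\overline t$ is a monomial in $\overline A_2$. So there are such lifts $y_j\in A_2$ and a unit $\epsilon\in A_2$ with $t-\epsilon\prod y_j^{e_j}\in H_2$. By (\ref{eqH}) this difference is in $t\,m_{A_3}$. Thus $t$ is a monomial in $A_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremL}]
Suppose first that $\nu$ has rank one. Replacing $f$ with a multiple is harmless, since a divisor of a monomial is a monomial. The algebraic local domain $\overline A$ has dimension $\le d$, so Lemma \ref{LemmaV} applies. By Lemma \ref{LemmaF}, $U_0$ is formally equal to the blowup $U$ of an ideal $J$ of $C$ which contains a power of $\pi$. The centers of $\hat V$ on $U$ and $U_0$ correspond. So the local ring $R_1$ of $U$ at the center of $\nu$ is regular, and $\pi$ is a monomial in $R_1$.

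Choose $j\in J$ of smallest value, so that $R_1$ is a localization of $C[J/j]$. Since $C\subset R[1/f]$, generators of this $R$-algebra can be written over a common denominator $b=jf^l\in R$. Both $j$ and $f$ divide a power of $\pi$ in $R_1$, so $bf$ is a monomial. This proves the first statement.

The class of quasi-excellent local domains of dimension $\le d$ is closed under quotients by prime ideals and under localizations of finitely generated birational extensions. So is the subclass of those of characteristic $p$. For such a class, Theorem 1.2 \cite{NS} states that if finite sets of nonzero elements can be made monomials in a regular birational extension along every rank one valuation, then they can along every valuation. Applying the first statement to the product of the elements, we obtain the second. If $R$ has characteristic $p$, then $\Lambda=k[t]_{(t)}$, and $\overline A$ is a local ring of a variety over $k$.
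\end{proof}

\section{Normal crossings along a component of the boundary}\label{SecComp}

Suppose that $X$ is an integral quasi-excellent scheme, and that $Z$ is a proper closed subset with irreducible components $Y,Z_1,\ldots,Z_s$. Let $\Sigma=\Sigma(X,Z)$ and $W=Y\cap(Z_1\cup\cdots\cup Z_s)$. We assume in this section that
$$
\Sigma\subset Z_1\cup\cdots\cup Z_s.
$$
Outside of $\Sigma$, the scheme $Y$ is regular and $W$ is an SNC divisor on $Y$.

\begin{Proposition}\label{PropT}
Suppose that for every blowup $Y_0\to Y$ with center in $\Sigma\cap Y$, the pair consisting of $Y_0$ and the preimage of $W$ has a resolution. Then there is a blowup $f:X'\to X$, with center in $\Sigma$, such that every point of the strict transform of $Y$ is good for $(X',f^{-1}(Z))$.
\end{Proposition}

\begin{proof}
Let $\fa$, $\fp$ and $\fq_i$ be the ideals of the reduced schemes $\Sigma$, $Y$ and $Z_i$. They are invertible outside of $\Sigma$. By 3) of the Introduction, a blowup $X_0\to X$ with center in $\Sigma$ makes them all invertible. Let $Y_0$ be the strict transform of $Y$, and let $Y_1\to Y_0$ be a resolution as in the hypothesis. Its center lies over $\Sigma$. Let $X_1$ be the blowup of $X_0$ with the same center. Then the strict transform of $Y$ in $X_1$ is the regular scheme $Y_1$, and the preimage $W_1$ of $W$ is an SNC divisor on $Y_1$.

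Let $\fp_1$ be the ideal of $Y_1$ in $X_1$. It agrees with $\fp\cO_{X_1}$ away from the preimage of $\Sigma$, so
$$
\fa^c\fp_1\subset\fp\cO_{X_1}
$$
for some $c$. Let $e$ be a bound for the orders of the ideals $\fq_i\cO_{Y_1}$ along the components of $W_1$. Set $N=c+e+1$, and let $X'$ be the blowup of $(\fp+\fa^N)\cO_{X_1}$. Its center lies over $\Sigma$. Since $\fa\cO_{Y_1}$ is invertible, the strict transform of $Y_1$ is isomorphic to $Y_1$.

Let $z$ be a point of this strict transform which lies over $\Sigma$. Let $\cO$ and $\cO'$ be the local rings of $X_1$ and $X'$ at $z$, and let $g$, $y$, $h_i$ generate $\fa\cO$, $\fp\cO$, $\fq_i\cO$. Then $\cO'$ is a localization of $\cO[y']$, where $y'=y/g^N$ vanishes on the strict transform. We have
\begin{equation}\label{eqT}
\fp_1\cO'\subset y'g^{e+1}\cO'.
\end{equation}
Thus $\cO'/y'\cO'=\cO_{Y_1,z}$, and so $\cO'$ is regular.

Let $x_1,\ldots,x_r\in\cO$ lift equations of the components of $W_1$ through $z$. Number them so that $x_1,\ldots,x_q$ correspond to the components on which $g$ vanishes. Then
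$$
g\equiv\epsilon\,x_1^{c_1}\cdots x_q^{c_q}\pmod{\fp_1},
$$
where $\epsilon$ is a unit and all $c_j\ge1$. By (\ref{eqT}), $g$ is a unit times $x_1^{c_1}\cdots x_q^{c_q}$ in $\cO'$.

Each $h_i$ is congruent modulo $\fp_1$ to a unit times a product of powers of $x_1,\ldots,x_r$. Let $\eta$ be the generic point of $V(x_{q+1},\ldots,x_r)$ in $\Spec\cO_{Y_1,z}$. Since $g$ does not vanish at $\eta$, this is a good point of $(X,Z)$. So the $h_i$ which vanish at $\eta$ restrict to part of a regular system of parameters in $\cO_{Y_1,\eta}$, and their product defines $W_1$ there. It follows that each $h_i$ involves at most one $x_j$ with $j>q$, that it does so to the first power, and that each such $x_j$ occurs in exactly one $h_i$. Thus
$$
h_i\equiv\epsilon_iM_i\quad\mbox{or}\quad h_i\equiv\epsilon_iM_ix_j\pmod{\fp_1},
$$
where $\epsilon_i$ is a unit, $j>q$, and $M_i$ is a product of powers of $x_1,\ldots,x_q$ with exponents at most $e$.

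Now $M_i$ divides $g^e$ in $\cO'$. By (\ref{eqT}), in the first case $h_i$ is a unit times $M_i$ in $\cO'$. In the second case $h_i=M_ix_j'$, where $x_j'\equiv\epsilon_ix_j\pmod{y'}$. The elements
$$
y',\ x_1,\ldots,x_q,\ x'_{q+1},\ldots,x'_r
$$
are part of a regular system of parameters in $\cO'$. The preimage of $Z$ is defined by $y'g^Nh_1\cdots h_s$, which is a monomial in these elements. So $z$ is good. The points which do not lie over $\Sigma$ were good to begin with.
\end{proof}

\section{Construction of a resolution of $X$ from resolutions of algebraic models}\label{SecRes}

We will say that a pair $(X,Z)$ is {\it admissible} if $X$ is integral and quasi-excellent, $Z$ is a proper closed subset containing the singular locus, and the following condition holds. Whenever a point of $\Sigma(X,Z)$ has residue characteristic $p>0$, either $p=0$ on $X$ or $V(p)\subset Z$. The condition is automatic if $X$ is a scheme over a field. For an admissible pair we have $\Sigma(X,Z)\subset Z$.

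\begin{Proposition}\label{PropR}
Suppose that ${\bf M}(d)$ holds, and that all admissible pairs of dimension less than $d$ have resolutions. Let $R$ be a quasi-excellent local domain of dimension $\le d$, and let $X$ be the blowup of a nonzero ideal of $R$, with closed fiber $E$. Let $Z$ be a proper closed subset of $X$ such that
$$
\Sigma(X,Z)\subset E\subset Z.
$$
If $R$ does not contain a field, suppose that $V(p)\subset Z$, where $p$ is the characteristic of $R/m_R$. Then there is a blowup $f:X'\to X$ with center in $E$ such that $\Sigma(X',f^{-1}(Z))=\emptyset$.
\end{Proposition}

\begin{proof}
The hypotheses are preserved by blowups with center in $E$, and we keep the letters $X$, $Z$ and $E$ after each of them. Blowing up $m_R\cO_X$, we may assume that this ideal is invertible. The irreducible components of $E$ then have codimension one, so they are components of $Z$. Call the other components of $Z$ horizontal.

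We first remove the bad points from the horizontal components. Let $Y$ be one of them. Then $\Sigma(X,Z)$ is contained in the union of the other components of $Z$, as was assumed in Section \ref{SecComp}. Let $Y_0$ be as in Proposition \ref{PropT}, and let $W_0$ be the preimage of $W$. We claim that $(Y_0,W_0)$ is admissible.

The bad points of this pair lie over $\Sigma(X,Z)\cap Y\subset W$. So $W_0$ contains the singular locus, and the bad points have the same residue characteristic as $R$. Suppose that this is $p>0$ and that $p\ne0$ on $Y$. Then $R$ does not contain a field, so $V(p)\subset Z$. The components of $V(p)$ have codimension one, so they are components of $Z$, and they are different from $Y$. Thus $V(p)\cap Y\subset W$, which proves the claim.

Since $\dim Y_0<d$, Proposition \ref{PropT} applies. After a blowup with center in $\Sigma(X,Z)$, there are no bad points on $Y$. This creates no new horizontal components, and further blowups with center in the bad locus do not affect a neighborhood of $Y$. Treating the horizontal components in turn, we may assume that $\Sigma(X,Z)$ is disjoint from all of them.

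Now cover $\Sigma(X,Z)$ by affine open sets $U^1,\ldots,U^m$ which meet $E$, are disjoint from the horizontal components, and are such that $m_R$ generates a principal ideal on each. Let $U^j=\Spec C$ be one of them, with $m_RC=\pi C$. Then $Z\cap U^j=V(\pi)$, and $C[1/\pi]$ is regular. If $R$ does not contain a field, then $V(p)\cap U^j\subset V(\pi)$, so that $\pi\in\sqrt{pC}$. By Theorem \ref{TheoremA}, $(C,\pi)$ is formally equal to $(C_0,t)$, where $C_0$ is flat and of finite type over a base ring, has smooth generic fiber, and has dimension $\le d$.

Suppose that we have constructed a blowup $X_{j-1}\to X$, with center in $\Sigma(X,Z)$, which has no bad points over $U^1,\ldots,U^{j-1}$. The part $U$ of $X_{j-1}$ over $U^j$ is the blowup of an ideal of $C$ containing a power of $\pi$. By Lemma \ref{LemmaF}, it is formally equal to a blowup $U_0$ of $\Spec C_0$ with center in $V(t)$. By ${\bf M}(d)$, the pair $(U_0,V(t))$ has a resolution. The bad points of $U$ and $U_0$ lie in $V(\pi)$ and $V(t)$, so Lemma \ref{LemmaF} transfers this to a resolution of $(U,V(\pi))$.

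Extend this resolution to a blowup $X_j\to X_{j-1}$ by taking the closure of its center. The center stays in the bad locus of $X_{j-1}$, since that locus is closed. So $X_j$ has no bad points over $U^1,\ldots,U^j$. We take $X'=X_m$.
\end{proof}

The following is the form of the main theorem which is suited to induction. The localization in its proof is that of Temkin \cite{Te}.

\begin{Theorem}\label{TheoremAdm}
Suppose that ${\bf M}(d)$ holds. Then every admissible pair $(X,Z)$ with $\dim X\le d$ has a resolution.
\end{Theorem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. For a blowup $f:X'\to X$ with center in $\Sigma(X,Z)$, let
$$
\Theta(f)=f\bigl(\Sigma(X',f^{-1}(Z))\bigr).
$$
This is a closed subset of $\Sigma(X,Z)$. Choose $f$ so that $\Theta(f)$ is minimal. Suppose that $\Theta(f)$ is not empty, and let $x$ be the generic point of one of its components.

Let $R=\cO_{X,x}$ and $X'_x=X'\times_X\Spec R$. All bad points of $X'_x$ lie in the closed fiber. The closed fiber is contained in the preimage of $Z$, since $x\in\Sigma(X,Z)\subset Z$. If $R$ does not contain a field, then $V(p)\subset Z$ by admissibility. So Proposition \ref{PropR} gives a blowup of $X'_x$, with center in the closed fiber, which has no bad points.

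Extend it to a blowup of $X'$. Its center lies over the closure of $x$, which is contained in $\Theta(f)$. The composite $f_1$ is a blowup of $X$ with center in $\Sigma(X,Z)$, and $\Theta(f_1)\subset\Theta(f)\setminus\{x\}$. This contradicts the choice of $f$. Thus $\Theta(f)$ is empty, and $f$ is a resolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremG}]
If $X$ is a scheme over a field, then $(X,Z)$ is admissible, and Theorem \ref{TheoremAdm} applies. If $X$ has characteristic $p>0$, then so does every scheme which occurs in the induction, and Theorem \ref{TheoremA} only produces base rings $k[t]_{(t)}$ of characteristic $p$.

Otherwise the function field of $X$ has characteristic zero. By a blowup with center in $\Sigma(X,Z)$, we may assume that $Z$ is the support of a Cartier divisor. The pair $(X\otimes\QQ,Z\otimes\QQ)$ is admissible. Extend a resolution of it to a blowup $X_1\to X$ with center in $\Sigma(X,Z)$, and let $Z_1$ be the preimage of $Z$.

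The closed set $\Sigma(X_1,Z_1)$ has no points of residue characteristic zero, so it is contained in $V(n)$ for some positive integer $n$. The pair $(X_1,Z_1\cup V(n))$ has all of its bad points in $V(n)$, so it is admissible. Let $X'\to X_1$ be a resolution of this pair. The composite $f:X'\to X$ is a blowup with center in $\Sigma(X,Z)\cup V(n)$, and $X'$ is regular. The set $f^{-1}(Z)$ is the support of a Cartier divisor and is contained in an SNC divisor, so it is an SNC divisor.
\end{proof}

\begin{thebibliography}{1000000000}
\bibitem{BGR} S. Bosch, U. G\"untzer and R. Remmert, Non-Archimedean Analysis, Springer, Berlin, 1984.
\bibitem{CoP1} V. Cossart and O. Piltant, Resolution of singularities of threefolds in positive characteristic I and II, J. Algebra 320 (2008), 1051--1082, and 321 (2009), 1836--1976.
\bibitem{CoP2} V. Cossart and O. Piltant, Resolution of singularities of arithmetical threefolds, J. Algebra 529 (2019), 268--535.
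\bibitem{C1} S.D. Cutkosky, Local monomialization and factorization of morphisms, Ast\'erisque 260, 1999.
\bibitem{C2} S.D. Cutkosky, Finite generation of extensions of associated graded rings along a valuation, arXiv:1704.05713.
\bibitem{CP} S.D. Cutkosky and O. Piltant, Ramification of valuations, Advances in Math. 183 (2004), 1--79.
\bibitem{CV} S.D. Cutkosky and Pham An Vinh, Ramification of local rings along valuations, arXiv:1309.0135.
\bibitem{EE} D. Eisenbud and E.G. Evans, Generating modules efficiently: theorems from algebraic $K$-theory, J. Algebra 27 (1973), 278--305.
\bibitem{E} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.
\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, Publ. Math. IHES 20 (1964) and 24 (1965).
\bibitem{HOST} F.J. Herrera Govantes, M.A. Olalla Acosta, M. Spivakovsky and B. Teissier, Extending a valuation centered in a local domain to the formal completion, Proc. London Math. Soc. 105 (2012), 571--621.
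\bibitem{H} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. of Math. 79 (1964), 109--326.
\bibitem{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (editors), Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents, Ast\'erisque 363--364, 2014.
\bibitem{L} J. Lipman, Desingularization of two-dimensional schemes, Ann. of Math. 107 (1978), 151--207.
\bibitem{M} H. Matsumura, Commutative Ring Theory, Cambridge University Press, 1986.
\bibitem{NS} J. Novacoski and M. Spivakovsky, Reduction of local uniformization to the rank one case, arXiv:1204.4751.
\bibitem{RG} M. Raynaud and L. Gruson, Crit\`eres de platitude et de projectivit\'e, Invent. Math. 13 (1971), 1--89.
\bibitem{Sz} E. Szab\'o, Divisorial log terminal singularities, J. Math. Sci. Univ. Tokyo 1 (1994), 631--639.
\bibitem{Te} M. Temkin, Desingularization of quasi-excellent schemes in characteristic zero, Advances in Math. 219 (2008), 488--522.
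\end{thebibliography}
\end{document}
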